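# On Galois descent in Logarithmic Topological Restriction Homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hesselholt conjectured that the logarithmic $\mathrm{TR}$ of a local field, viewed as a pro-system, is given in positive degrees by the Galois invariants of the $\mathrm{TR}$ of an algebraic closure. We prove this at every prime. We deduce it from a Beilinson–Lichtenbaum theorem in all dimensions: for complete regular rings with normal crossings reduction of arbitrary multiplicities, the graded pieces of logarithmic $\mathrm{TR}$ modulo $p$ are truncated Galois cohomology. The proof uses the weight truncations of $\mathrm{THH}(\mathbb S[t^{\pm1}])$ to invert Frobenius with a loss that disappears after rounding.

## 1. Introduction

Hesselholt and Madsen [HM03] computed the $p$-adic $K$-theory of a local field $K$ from a tower of spectra $\mathrm{TR}^n(\mathcal O_K|K)$. This tower is built from the cofiber $\mathrm{THH}(\mathcal O_K|K)$ of the transfer from the residue field. Its Frobenius fixed points recover $K$-theory in positive degrees, where Galois descent holds. In his 2002 ICM address, Hesselholt conjectured that descent already holds for the tower itself ([Hes02]; see also [Hes06]).

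Lundemo [Lun25] recently identified the cofiber of the transfer with the logarithmic $\mathrm{THH}$ of Rognes [Rog09, RSS26]. He works in the universal case $\mathbb S[t]$, where that cofiber is the part of non-negative weight in $\mathrm{THH}(\mathbb S[t^{\pm1}])$. The weights control the module structures there, and the general case follows by base-change. We apply this method to all the weight truncations at once, and use it to prove Hesselholt's conjecture.

**1.1. Local fields.** Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field $k$ of characteristic $p$, and let $G=\mathrm{Gal}(\bar K/K)$. Write $\mathrm{TR}^n(\mathcal O_{\bar K}|\bar K)$ for the colimit over the finite extensions of $K$. Pro-systems are formed along the restriction maps $R$.

**Theorem A.** *Let $p$ be any prime and let $q>0$.*

1. *The canonical map*
$$\{\mathrm{TR}^n_q(\mathcal O_K|K;\mathbb Q_p/\mathbb Z_p)\}_n\longrightarrow\{\mathrm{TR}^n_q(\mathcal O_{\bar K}|\bar K;\mathbb Q_p/\mathbb Z_p)^{G}\}_n$$
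*is an isomorphism of pro-abelian groups.*
2. *The groups $H^a(G,\mathrm{TR}^n_q(\mathcal O_{\bar K}|\bar K;\mathbb Q_p/\mathbb Z_p))$ vanish for all $a>0$ and all $n$. So does the higher continuous cohomology of this pro-system of $G$-modules.*

The substance is in (1). The levelwise vanishing in (2) is a short consequence of theorems of Lang and Tate.

**1.2. Earlier work.** For odd $p$, Hesselholt–Madsen [HM03] proved descent along tamely ramified extensions, and Hesselholt [Hes06] determined the groups for $\bar K$. The closest result we know is due to Mathew [Mat21]. He proves that $K(1)$-localized $\mathrm{TR}$ satisfies pro-Galois descent in the generic fiber, and that $\mathrm{TR}$ of a smooth $\mathcal O_K$-algebra is $K(1)$-local in large degrees. This gives a descent spectral sequence for the inverse limit $\lim_n\mathrm{TR}^n$, which he relates to the conjecture.

An inverse limit does not determine its pro-system, and the groups of invariants in Theorem A have no evident finiteness property. We therefore work at finite level throughout.

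**1.3. Normal crossings reduction.** Let $A$ be a noetherian domain of characteristic $0$ with a regular sequence $x=(x_1,\dots,x_\rho)$. We assume that:

* $A$ is complete along $(x_1,\dots,x_\rho)$;
* $pA=x^eA$ for a multi-index $e=(e_1,\dots,e_\rho)$ of positive integers; and
* $A_0=A/(x_1,\dots,x_\rho)$ is regular and has a $p$-basis $y_1,\dots,y_{d-\rho}$ consisting of units.

One example is a complete discrete valuation ring of mixed characteristic whose residue field satisfies $[k:k^p]=p^{d-1}$. More generally, one may take any complete regular local ring of mixed characteristic with $F$-finite residue field whose reduced special fiber has strict normal crossings. The $e_b$ may be divisible by $p$.

Let $G=\pi_1(\operatorname{Spec}A[1/p])$. Let $\bar A$ be the normalization of $A$ in the universal cover of $A[1/p]$, and let $\mathcal O$ be its $p$-completion. In 2.8 we filter $\mathrm{TR}^n(A,\langle x\rangle)/p$, with graded pieces $\mathrm{TR}^n(j)[2j]$ for $j\ge0$.

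**Theorem B.** *For $j\ge1$, the comparison map induces a pro-isomorphism on cohomology*
$$\{\mathrm{TR}^n(j)\}_n\longrightarrow\{\tau^{\le j}R\Gamma(G,\mathrm{TR}^n_{2j}(\mathcal O)/p)\}_n .$$
*If $p^{\nu-1}(p-1)\ge(j+1)\max_b e_b$, then the kernel and cokernel on $H^a$ are annihilated by $R^{\nu+a+2}$. Moreover, $\{H^a(G,\mathrm{TR}^n_{2j}(\mathcal O)/p)\}_n$ is pro-zero for $a>d$.*

**Theorem C.** *Suppose that $G$ has finite $p$-cohomological dimension. Then*
$$\{\mathrm{TR}^n(A,\langle x\rangle)/p\}_n\longrightarrow\{\mathrm{TR}^n(\mathcal O)^{hG}/p\}_n$$
*is a pro-isomorphism on $\pi_q$ for $q\ge\max(1,d-1)$.*

The hypothesis on $G$ holds when $A$ is a discrete valuation ring [Kat82].

**1.4. The role of the weights.** Up to almost zero modules, Galois cohomology is computed by the perfection of a cosimplicial ring that computes $\mathrm{TR}$. To return from the perfection we invert Frobenius repeatedly, at the cost of a pole each time. In the critical degree $a=j$, the accumulated pole slightly exceeds what $\mathrm{TR}^n$ allows. But the weights prime to $p$ in $\mathrm{THH}(\mathbb S[t^{\pm1}])$ are invisible to the Tate construction. We may therefore round pole orders down, and the excess disappears.

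The decompletion argument is modelled on Tate's normalized traces [Tat67]. Descent from relative $\mathrm{THH}$ is taken from [BMS19, KN22, LW22]. Proposition 3.5 is a logarithmic form of the $F$-smoothness of regular rings [BM23], and its reduction to a graded case is in the spirit of [HW22].

**1.5. Conventions.** Topological Hochschild homology and the spectra built from it are implicitly $p$-completed. We write $\mathbb T$ for the circle group, and call a spectrum *even* if its odd homotopy groups vanish. A cosimplicial abelian group is identified with its cochain complex. Inequalities, floors and ceilings of multi-indices are taken componentwise.

**1.6. Outline.** Section 2 constructs the weight truncations and the comparison map. Section 3 proves Theorems B and C, and Section 4 deduces Theorem A.

## 2. Weight truncations of logarithmic THH

**2.1. The universal case.** For a commutative monoid $Q$, give $\mathbb S[Q]$ the trivial $\mathbb T$-action and the Frobenius induced by multiplication by $p$. The augmentation $\mathrm{THH}(\mathbb S[Q])\to\mathbb S[Q]$ is cyclotomic, so $\mathrm{THH}(-/\mathbb S[Q])$ is a cyclotomic spectrum. The augmentation is a $p$-adic equivalence when $Q$ is a finite product of copies of $\mathbb N[1/p]$ and $\mathbb Z[1/p]$ [BMS19, §11.1].

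Put $\Lambda=\mathbb Z^d$ and $P=\mathbb N^\rho\times\mathbb Z^{d-\rho}$, and call the first $\rho$ coordinates $t_1,\dots,t_\rho$. Using the sum map $\Lambda^{m+1}\to\Lambda$, set
$$U^m=\mathrm{THH}(\mathbb S[\Lambda]/\mathbb S[\Lambda^{m+1}]),\qquad m\ge-1 .$$
This is the augmented Čech nerve of $\mathrm{THH}(\mathbb S[\Lambda])\to\mathbb S[\Lambda]$. That map has $1$-connective fiber, so $U^{-1}\to\mathrm{Tot}_sU^\bullet$ has $(s+1)$-connective fiber.

The spectra $U^m$ are graded by $\Lambda$. For $r\in\mathbb Z^\rho$, let $U^m_{\ge r}$ be the sum of the weights whose first $\rho$ coordinates are at least $r$. For $m\ge0$, splitting the sum map gives
$$U^m\simeq\mathbb S[\Lambda]\otimes\mathrm{THH}(\mathbb S/\mathbb S[\Lambda^m]),$$
with the second factor in weight zero. Hence $U^m_{\ge0}=\mathrm{THH}(\mathbb S[P]/\mathbb S[P^m])$, where $P^m\subset\Lambda^{m+1}$ is the preimage of $P$. Moreover, $U^m_{\ge r}$ is equivariantly free on $t^r$ over $U^m_{\ge0}$.

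In one variable, let $X_w^m$ denote the part of weight $w$. Then $X_w:=X_w^{-1}$ is the unreduced suspension spectrum of a circle on which $\mathbb T$ acts with speed $w$. As a cyclotomic spectrum, $X_0\simeq\mathbb S^{\rm triv}\oplus\mathbb S^{\rm triv}[1]$ [Lun25, §2].

**Lemma 2.2.** *Let $E$ be a connective spectrum with $\mathbb T$-action whose underlying spectrum is an even $\mathbb F_p$-module. Let $\Phi$ be the identity, $(-)^{t\mathbb T}$ or $(-)^{tC_p}$. In the last case, assume that $\Phi(E\otimes X^m_w)$ is even for $m\ge0$. Then*
$$H^a\big(\pi_{2j}\Phi(E\otimes X_w^\bullet)\big)=\begin{cases}\pi_{2j-a}\Phi(E\otimes X_w)&a=0,1,\\0&a>1.\end{cases}$$
*For the two Tate constructions, this complex is acyclic if $p\nmid w$.*

*Proof.* Non-equivariantly, $X_w^\bullet$ is the Čech nerve of $\mathbb S[S^1]\to\mathbb S$. Its $\mathbb F_p$-homology is the cobar complex of $H_*(\mathbb{CP}^\infty)$, which has cohomology only in degrees $0$ and $1$. This gives the vanishing for $a>1$ when $\Phi$ is the identity.

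For an even connective $Y$, the group $\pi_{2j}Y^{t\mathbb T}$ has a natural complete filtration with graded pieces $\pi_{2i}Y$. The vanishing therefore holds for $(-)^{t\mathbb T}$. No $\lim^1$ occurs, since the tower in top cohomological degree has surjective transition maps.

Let $\lambda$ be the character $z\mapsto z^p$. Under our assumption, the Gysin sequence
$$(Y\otimes S^{-\lambda})^{t\mathbb T}\to Y^{t\mathbb T}\to Y^{tC_p}$$
is short exact on homotopy groups for $Y=E\otimes X_w^m$. This gives the vanishing for $(-)^{tC_p}$.

By the connectivity estimate in 2.1, totalization commutes with homotopy orbits here, and hence with $\Phi$. The descent spectral sequence has two columns and even rows, which gives the formula. If $p\nmid w$, then $E\otimes X_w$ is induced from the trivial group, so its Tate constructions vanish. ∎

**2.3. Base-change.** Map $\mathbb Z[P]$ to $A$ using the $x_b$ and lifts of the $y_i$. Define
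$$T_r^m=\mathrm{THH}(A)\otimes_{\mathrm{THH}(\mathbb S[P])}U^m_{\ge r},\qquad T^m=T_0^m .$$
By definition $T^{-1}=\mathrm{THH}(A,\langle x\rangle)$, and $T^m=\mathrm{THH}(A/\mathbb S[P^m])$ for $m\ge0$. The connectivity estimate gives
$$\mathrm{TR}^n(A,\langle x\rangle)\simeq\mathrm{Tot}\,\mathrm{TR}^n(T^\bullet).$$

Over a non-negatively graded ring, a module concentrated in one weight is canonically restricted from the weight zero quotient. Apply this to the grading by the $b$th coordinate, and write $1_b$ for the $b$th unit vector. We obtain
$$T^\bullet_r/T^\bullet_{r+1_b}\simeq E^\bullet\otimes X^\bullet_{r_b},\tag{2.1}$$
where $E^\bullet$ is constructed like $T_r^\bullet$ from $A/x_b$ and the other $d-1$ coordinates. Its terms are $\mathbb F_p$-modules.

The right side of (2.1) is the diagonal of a bicosimplicial object, so its cohomology can be computed one direction at a time. Every term of a bicosimplicial object is a retract of a diagonal term. Evenness can therefore be checked on the diagonal.

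For $J\subset\{1,\dots,\rho\}$, let $T_J^m$ be the quotient of $T^m$ obtained by killing the positive weights in the coordinates $b\in J$. It is the cyclotomic ring $\mathrm{THH}(A_J/\mathbb S[P_J^m])$, where $A_J=A/(x_b:b\in J)$ and $P^m_J$ is the corresponding face of $P^m$. Formula (2.1) holds equally for $T_J$ and $b\notin J$.

**2.4. Adjoining roots.** Let $S_J^m$ be the $p$-completion of $A_J\otimes_{\mathbb Z[P_J^m]}\mathbb Z[P_J^m[1/p]]$, and put $S^m=S^m_\emptyset$.

The $p$-basis provides a section $A_0\to A/p$. Comparing $x$-adic graded rings shows that $A/p\cong A_0[[t]]/(t^e)$. Since $(y,t)$ is a $p$-basis of $A_0[[t]]$, we get $S^0/p=A_0[[t]]_{\rm perf}/(t^e)$. Thus $S^0$ is perfectoid [BMS18, Lemma 3.10], and $S^0_J$ is perfect for $J\ne\emptyset$.

The ring $S^m_J$ is the completed group ring of $(\mathbb Z[1/p]/\mathbb Z)^{dm}$ over $S^0_J$. It is a quotient of a perfectoid ring by a regular sequence, hence quasiregular semiperfectoid. By 2.1,
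$$\mathrm{THH}(S_J^m)\simeq T_J^m\otimes_{\mathbb S[P_J^m]}\mathbb S[P_J^m[1/p]].\tag{2.2}$$
The last factor is free on a set of monomials containing $1$. So $T_J^m\to\mathrm{THH}(S_J^m)$ splits as an equivariant module map.

We use the following results of [BMS19, §§6–8].

* We have $\pi_*\mathrm{TC}^-(S^0)=A_{\inf}[u,v]/(uv-\xi)$ and $\varphi(v)=\varphi(\xi)v$. Here $\xi$ generates the kernel of $A_{\inf}\to S^0$, so it is a unit times $t^e$ modulo $p$.
* The spectrum $\mathrm{THH}(S^m)$ is even. Multiplication by $u$ is injective on its homotopy groups, with degreewise finite free cokernel over $S^m$.
* For a quasiregular semiperfect $\mathbb F_p$-algebra $S$, the spectrum $\mathrm{THH}(S)^{tC_p}\simeq\mathrm{HP}(S/\mathbb F_p)$ is even.

We also use that $\pi_0\mathrm{TC}^-(S^m)$, with its Frobenius, is the Nygaard completion of the initial prism of $S^m$ [BS22, Theorem 13.1].

**Lemma 2.5.** *For $m\ge 0$, the spectrum $T^m_J$ is even, and its homotopy groups are finite projective $A_J$-modules. If $J\neq\emptyset$, then $(T_J^m)^{tC_p}$ is even.*

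*Proof.* Reduce (2.2) modulo $p$ and descend along the faithfully flat map $A/p\to S^m/p$. This proves the first assertion for $J=\emptyset$. It follows for all $J$ because $x$ is a regular sequence. The last assertion follows from the splitting. ∎

**2.6. The lattices $M(r)$.** Let $B=\pi_0(T^\bullet)^{h\mathbb T}/p$. This cosimplicial ring has a complete Nygaard filtration $N^i$, with $\mathrm{gr}^iB=\pi_{2i}T^\bullet/p$ and $N^i=B$ for $i\le0$.

The module $B\{j\}=\pi_{2j}(T^\bullet)^{t\mathbb T}/p$ is levelwise free on $v^{-j}$, where $v$ is now a complex orientation. We have $\pi_{2j}(T^\bullet)^{h\mathbb T}/p=N^jB\{j\}$.

The class $v$ is well defined up to a factor in $1+N^1$. The same is true of $t_b\in B^m$: the ratios of the $m+1$ choices are units of $P^m$ that map to $1$ in $A$. Put
$$c_n=(p+p^2+\dots+p^n)e,\qquad c_0=0,$$
so that $c_{n+1}=p(c_n+e)$.

**Lemma 2.7.** *The element $t^e$ lies in $N^1$ and is a non-zero-divisor. The cyclotomic Frobenius on $B$ is the $p$th power map. Up to units, $\varphi(v)=t^{pe}v$, and the Euler class of the character $z\mapsto z^{p^n}$ is $t^{c_n}v$.*

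*Proof.* The splitting in 2.4 lets us check everything, including equalities of principal ideals, in $\pi_0\mathrm{TC}^-(S^m)/p$. There the symbol of $\xi$ is the non-zero-divisor $u$, and the claims about Frobenius were recalled in 2.4.

Frobenius is equivariant for $\mathbb T\cong\mathbb T/C_p$. It therefore sends the Euler class of a character to a unit multiple of the Euler class of its $p$th power. The last claim follows by induction on $n$. ∎

Fix $j$. For $r\in\mathbb Z^\rho$, put
$$M(r)=t^rB\{j\}=\pi_{2j}(T_r^\bullet)^{t\mathbb T}/p .$$
Frobenius extends to $B\{j\}[1/t^e]$. Since elements of $N^i$ are multiples of $v^i$, Lemma 2.7 gives maps
$$\varphi\colon N^iM(r)\to M\big(p(r+(i-j)e)\big),\qquad i\ge0.\tag{2.3}$$
For $i=0$, the linearization of this map is an isomorphism.

By the Gysin sequences, $(T^m)^{hC_{p^n}}/p$ and $(T^m)^{tC_{p^n}}/p$ are even. Their groups $\pi_{2j}$ form the cosimplicial modules
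$$C^n_h=N^jM(0)/N^{j+1}M(c_n),\qquad C^n_t=M(0)/M(c_n).$$
In particular, the last assertion of Lemma 2.5 also holds for $J=\emptyset$.

**2.8. The filtration on $\mathrm{TR}$.** For a connective cyclotomic spectrum $Y$, one has
$$\mathrm{TR}^{n+1}(Y)=Y^{hC_{p^n}}\times_{Y^{tC_{p^n}}}\mathrm{TR}^n(Y),$$
with $R$ the projection [NS18, Theorem II.4.10]. Take $Y=T^m$ and reduce modulo $p$. Give each homotopy fixed point and Tate term its double-speed Whitehead filtration, and totalize over $m$.

This defines a complete and exhaustive filtration of $\mathrm{TR}^n(A,\langle x\rangle)/p$. Its graded pieces $\mathrm{TR}^n(j)[2j]$ are given by the homotopy pullbacks
$$\mathrm{TR}^1(j)=C_h^0,\qquad\mathrm{TR}^{n+1}(j)=C_h^n\times_{C_t^n}\mathrm{TR}^n(j).\tag{2.4}$$
Here $\mathrm{TR}^n(j)$ maps to $C_t^n$ through $\varphi\colon C_h^{n-1}\to C_t^n$. These complexes vanish for $j<0$.

**2.9. The comparison map.** The ring $\mathcal O$ is perfectoid. Indeed, for $a\in\bar A$ the equation $z^{p^2}-pz=a$ is étale over $\bar A[1/p]$, so Frobenius is surjective on $\bar A/p$. Its kernel is generated by $p^{1/p}$, by normality.

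Let $Z$ be the profinite $G$-set of compatible systems of $p$-power roots in $\bar A$ of the $x_b$ and the lifted $y_i$. For $m\ge-1$ and $l\ge0$, consider the perfectoid rings of continuous functions
$$D^{m,l}=C(Z^{m+1}\times G^{l+1},\mathcal O)^G\cong C(Z^{m+1}\times G^l,\mathcal O).$$
By definition, $\mathrm{TR}^n(\mathcal O)^{hG}=\mathrm{Tot}\,\mathrm{TR}^n(D^{-1,\bullet})$.

For fixed $l$, a point of $Z$ splits the augmented cosimplicial ring $D^{\bullet,l}$. Evaluation of roots gives maps $S^m\to D^{m,l}$. With (2.2), we obtain a map
$$\gamma\colon\mathrm{TR}^n(A,\langle x\rangle)\to\mathrm{TR}^n(\mathcal O)^{hG}$$
of $\mathrm{TR}^n(A)$-algebras.

For the perfectoid ring $D=D^{m,l}$, the analogue of $B$ is the tilt $D^\flat$, with $N^i=(\xi^i)$. Thus $\varphi\colon C_h^{n-1}\to C_t^n$ is bijective for $j\ge0$. It follows that $\mathrm{TR}^n(D)$ is even with $p$-torsion-free homotopy groups, that $\mathrm{TR}^n_{2j}(D)/p=C^n_t$, and that $R=\mathrm{can}\circ\varphi^{-1}$. On graded pieces, $\gamma$ therefore gives maps
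$$\mathrm{TR}^n(j)\to R\Gamma(G,\mathrm{TR}^n_{2j}(\mathcal O)/p).$$

## 3. Logarithmic TR and Galois cohomology

**3.1. Plan of the proof of Theorem B.** There are four steps.

(a) The cohomology of $M(r)$ depends only on $\lceil r/p\rceil$ (Proposition 3.3).

(b) The Frobenius (2.3) is invertible on cohomology in degrees at most $i$ (Proposition 3.5).

(c) By (a) and (b), passing to the perfection of $B$ does not change the pro-system (Proposition 3.8).

(d) The perfection computes Galois cohomology up to an error killed by restriction (Lemma 3.10).

**3.2. Rounding.** The first step is a consequence of the weight decomposition.

**Proposition 3.3.** *The inclusion $M(p\lceil r/p\rceil)\subset M(r)$ is a quasi-isomorphism.*

*Proof.* The quotient has a finite filtration with graded pieces $M(s)/M(s+1_b)$, where $p\nmid s_b$. By (2.1), such a piece is $\pi_{2j}$ of $(E^\bullet\otimes X^\bullet_{s_b})^{t\mathbb T}/p$.

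These Tate spectra are even both before and after reduction modulo $p$, by Lemmas 2.5 and 2.7. So their homotopy groups are $p$-torsion-free. For each fixed term of $E^\bullet$, Lemma 2.2 shows that the complex in the remaining direction is acyclic. It stays acyclic modulo $p$. ∎

**3.4. The Frobenius.** The weights also reduce the study of Frobenius to the ring $A_0$.

**Proposition 3.5.** *Let $i\ge0$. The cohomology of $\mathrm{gr}^iB$ lies in degrees at most $\min(i,d)$. The cohomology of the cone of (2.3) lies in degrees at least $i+1$.*

*Proof.* **Step 1: the ring $A_0$.** Put $\Lambda_0=\mathbb Z^{d-\rho}$ and $E_0^m=\mathrm{THH}(A_0/\mathbb S[\Lambda_0^{m+1}])$. We claim that, for every integer $i$, the map $\varphi\colon\pi_{2i}E_0^\bullet\to\pi_{2i}(E_0^\bullet)^{tC_p}$ is equivalent to
$$\tau^{\le i}\Omega^*_{A_0}\to\Omega^*_{A_0}.\tag{3.1}$$

Let $\kappa^\bullet$ be the Čech nerve of $A_0\to(A_0)_{\rm perf}$. With $\mathrm{THH}(\kappa^\bullet)$ in place of $E_0^\bullet$, the claim is [BMS19, Theorem 8.17, Corollary 8.18]. That result is stated for smooth algebras. Its proof uses only projectivity of the cotangent complex and the Cartier isomorphism, both of which hold for $A_0$.

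We compare the two resolutions through $\mathrm{THH}(\kappa^l/\mathbb S[\Lambda_0^{m+1}])$.

For fixed $l$, the map $\mathrm{THH}(\mathbb S[\Lambda_0])\to\mathrm{THH}(\kappa^l)$ factors equivariantly through $\mathbb S[\Lambda_0]$, since the $y_i$ have compatible $p$-power roots in $\kappa^l$. So the resolution in $m$ is split.

For fixed $m$, the homotopy groups in question have complete natural filtrations with graded pieces $(\bigwedge^sL_{-/\mathbb F_p[\Lambda_0^{m+1}]})[-s]$. This follows from the identifications $\mathrm{THH}/u=\mathrm{HH}$ and $\mathrm{THH}^{tC_p}=\mathrm{HP}$ in characteristic $p$. These pieces satisfy flat descent [BMS19, Theorem 3.1], which proves the claim.

**Step 2: the deepest stratum.** Let $K_J^i$ be the cone of $\varphi\colon\pi_{2i}T_J^\bullet\to\pi_{2i}(T_J^\bullet)^{tC_p}$. For $J=\{1,\dots,\rho\}$, we have
$$T_J^\bullet=E_0^\bullet\otimes(X_0^\bullet)^{\otimes\rho}.$$
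Apply Lemma 2.2 and the splitting of $X_0$ once for each factor. The Frobenius then acquires a finite filtration whose graded pieces are copies of (3.1) for $i-s$, shifted by $[-s]$, with $0\le s\le\rho$. Since $\Omega^*_{A_0}$ lies in degrees at most $d-\rho$, we find for this $J$ that
$$\pi_{2i}T_J^\bullet\in D^{\le\min(i,d)},\qquad K_J^i\in D^{\ge i+1}.\tag{3.2}$$

**Step 3: the other strata.** Both complexes in (3.2) are complexes of $A$-modules, with $x_b$ acting on the Tate term by $t_b^p$. They are derived $x_b$-complete. For the source this follows from Lemma 2.5. For the target we use in addition that the Tate construction preserves $t_b$-completeness of connective spectra.

Let $b\notin J$. The source of $\varphi$ modulo $x_b$ is $\pi_{2i}T^\bullet_{J\cup\{b\}}$. The target modulo $t_b^p$ is filtered by the powers $t_b^w$ with $0\le w<p$. By evenness and (2.1), its graded pieces are $\pi_{2i}(E^\bullet\otimes X_w^\bullet)^{tC_p}$. Those with $w\ne0$ are acyclic by Lemma 2.2. Hence
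$$K_J^i/x_b\simeq K^i_{J\cup\{b\}} .$$

By completeness and descending induction, (3.2) holds for all $J$. Since $pA=x^eA$, the complex $K^i_\emptyset/p$ is a finite extension of complexes $K^i_{\{b\}}$. This proves the first assertion. It also shows that the cone of
$$\varphi\colon\mathrm{gr}^iB\to t^{pei}B/t^{pe(i+1)}B\tag{3.3}$$
lies in $D^{\ge i+1}$.

**Step 4: twists.** Filter the source of (2.3) by the Nygaard filtration and its target by the powers of $t^{pe}$. Both filtrations are complete.

The generator $t^rv^{-j}$ of $M(r)$ is well defined up to $1+N^1$, so its Frobenius is well defined up to $1+t^{pe}B$. These generators identify the graded pieces of (2.3), cosimplicially, with the maps (3.3) for the indices $i'\ge i$. The second assertion follows. ∎

**Corollary 3.6.** *For $j\ge0$ we have $\mathrm{TR}^n(j)\in D^{\le j}$. For $a\le j$ we have $H^a\mathrm{TR}^n(j)=H^a(C_t^n)$, with $R$ corresponding to $\mathrm{can}\circ\varphi^{-1}$. All quotients $M(r)/M(s)$ with $r\le s$ lie in $D^{\le d}$.*

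*Proof.* The fiber of $C_h^n\to C_t^n$ is the fiber of
$$M(c_n)/N^{j+1}M(c_n)\to M(0)/N^jM(0),$$
which lies in $D^{\le j}$. Next, Proposition 3.5 for $i=j$ and $i=j+1$ shows that $\varphi\colon C^{n-1}_h\to C_t^n$ has cone in $D^{\ge j+1}$. The first two assertions now follow from (2.4) by induction on $n$. Finally, the Nygaard filtration shows that $M(r)\in D^{\le d}$. ∎

**3.7. Returning from the perfection.** Fix $j\ge1$ and $a\le j$. For $\alpha,\beta\in\mathbb N^\rho$ with $\beta-\alpha\le c_n$, put
$$H_n(\alpha,\beta)=H^a\big(M(-\alpha)/M(c_n-\beta)\big).$$
Thus $H_n(0,0)=H^a\mathrm{TR}^n(j)$. Increasing $\alpha$ and $\beta$ gives maps that we denote by $\mathrm{nat}$. Frobenius gives maps
$$\varphi\colon H_n(\alpha,\beta)\to H_{n+1}\big(p(\alpha+je),\,p(\beta+(j+1)e)\big).$$

Write $\alpha'=\lfloor\alpha/p\rfloor$ and $\beta'=\lfloor\beta/p\rfloor$. Whenever its source and target are defined, let $\psi\colon H_{n+1}(\alpha,\beta)\to H_n(\alpha',\beta')$ be the composite
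$$H_{n+1}(\alpha,\beta)\xleftarrow{\ \cong\ }H_{n+1}(p\alpha',p\beta')\xleftarrow[\cong]{\ \varphi\ }H^a\Big(\frac{N^jM(-\alpha')}{N^{j+1}M(c_n-\beta')}\Big)\longrightarrow H_n(\alpha',\beta').$$
The two isomorphisms come from Propositions 3.3 and 3.5. For $\alpha=\beta=0$ we have $\psi=R$.

Both $\varphi$ and $\psi$ commute with $\mathrm{nat}$, and
$$\psi\varphi=\mathrm{nat},\qquad\varphi\psi=\mathrm{nat}.\tag{3.4}$$
The first identity follows from the inclusions $M(r)\subset N^iM(r-ie)$. The second holds because Frobenius commutes with inclusions of lattices.

Let $\tilde B=\operatorname{colim}_\varphi B$. Since (2.3) linearizes to an isomorphism for $i=0$, we have
$$\tilde H_n:=H^a(C_t^n\otimes_B\tilde B)=\operatorname*{colim}_l\ H_{n+l}\big(jc_l,(j+1)c_l\big),\tag{3.5}$$
where the colimit is taken along $\varphi$. The restriction $R=\mathrm{can}\circ\varphi^{-1}\colon\tilde H_{n+1}\to\tilde H_n$ sends stage $l$ to stage $l+1$ by $\mathrm{nat}$. Let $\iota\colon H_n(0,0)\to\tilde H_n$ be the map from stage $0$. It commutes with $R$ by (3.4).

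**Proposition 3.8.** *Suppose that $p^{\nu-1}(p-1)\ge(j+1)\max_be_b$. For $n\ge1$ there is a map $\sigma\colon\tilde H_{n+\nu}\to H_n(0,0)$ with $\sigma\iota=R^\nu$ and $\iota\sigma=R^\nu$.*

*Proof.* Apply $\psi^i$ to stage $l$ of $\tilde H_{n+\nu}$, for $0\le i\le l+\nu$. The target is
$$H_{n'}\big(\lfloor jc_l/p^i\rfloor,\lfloor(j+1)c_l/p^i\rfloor\big),\qquad n'=n+\nu+l-i.$$
This group is defined, because $c_l/p^i\le p^{l-i+1}e\le c_{n'}$.

We have $c_l<p^{l+1}e/(p-1)$, so every component of $(j+1)c_l$ is smaller than $p^{l+\nu}$. For $i=l+\nu$ both floors therefore vanish, and $\psi^{l+\nu}$ lands in $H_n(0,0)$ for every $l$.

By the first identity in (3.4), $\psi^{l+1+\nu}\varphi=\psi^{l+\nu}$ on stage $l$. So these maps define $\sigma$ on the colimit, and $\sigma\iota=\psi^\nu=R^\nu$. By the second identity, $\varphi^{l+\nu}\psi^{l+\nu}=\mathrm{nat}$, which says that $\iota\sigma=R^\nu$. ∎

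**3.9. Almost purity.** It remains to compare the perfection with Galois cohomology.

**Lemma 3.10.** *Let $j\ge1$. For every $a\ge -1$, the map $R^{a+2}$ is zero on $H^a$ of the cones of*
$$C_t^n\otimes_B\tilde B\to R\Gamma(G,\mathrm{TR}^n_{2j}(\mathcal O)/p).$$

*Proof.* Fix the cosimplicial degree $m$, and let $B'=\pi_0\mathrm{TC}^-(S^m)/p$. By (2.2), an element of $B'$ is, modulo any $N^i$, a finite $B^m$-linear combination of monomials from $P^m[1/p]$. Also $\varphi(N^i)\subset t^{pei}B'$, and $B^m\to B'$ is split. So $B^m$ and $B'$ have the same $t^e$-completed perfection. By [BS22, Corollary 7.3, Theorem 13.1], this is the tilt of $S^m_{\rm perfd}$, the universal perfectoid ring under $S^m$.

Pull back the universal cover of $A[1/p]$ to $S^m_{\rm perfd}[1/p]$. This gives a pro-étale cover with affinoid perfectoid Čech nerve, which we now identify.

Before completion, $S^m$ is integral over $A$, and its generic fiber corresponds to the $G$-set $Z^{m+1}$. Tensoring this generic fiber with $l+1$ copies of $\bar A[1/p]$ gives the locally constant functions $Z^{m+1}\times G^l\to\bar A[1/p]$. The integral closure of $A$ in this ring consists of the $\bar A$-valued functions. By the universal property of $S^m_{\rm perfd}$, the Čech nerve is therefore $D^{m,\bullet}[1/p]$.

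On affinoid perfectoid spaces, the higher pro-étale cohomology of $\mathcal O^{\flat+}$ is almost zero [Sch17, §8]. Hence, for every $c\in\mathbb N^\rho$, the cone of
$$\tilde B^m/t^c\to(D^{m,\bullet})^\flat/t^c$$
has cohomology killed by all $t^{e/p^h}$.

On perfect rings, $R$ is the isomorphism $\varphi^{-1}$ followed by
$$M(je)/M(c_n+(j+1)e)\to M(0)/M(c_n).$$
For fixed $m$, this last map is $t^{je}$ times a linear map. Since $j\ge1$, it is zero on the cohomology of the cones. In the spectral sequence over $m$, the group $H^a$ of the total cone has at most $a+2$ graded pieces. The lemma follows. ∎

**3.11. Conclusion of the proofs.**

*Proof of Theorem B.* By Corollary 3.6, the comparison map factors through $\tau^{\le j}$. For $a\le j$, it induces the composite
$$H_n(0,0)\xrightarrow{\ \iota\ }\tilde H_n\to H^a(G,\mathrm{TR}_{2j}^n(\mathcal O)/p).$$
The kernel and cokernel of the first map are killed by $R^\nu$, by Proposition 3.8. Those of the second are killed by $R^{a+2}$, by Lemma 3.10.

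Formula (3.5) holds in every cohomological degree, and its right side vanishes for $a>d$ by Corollary 3.6. Lemma 3.10 then gives the last assertion. ∎

*Proof of Theorem C.* The cone of $\gamma/p$ has a complete filtration. Cohomological degree $a$ of its $j$th graded piece contributes to $\pi_{2j-a}$. By the hypothesis on $G$, only finitely many $j$ contribute to each homotopy group, uniformly in $n$.

For $j\ge1$, Theorem B shows that the contribution is pro-zero unless $j<a\le d$. In that case $2j-a\le d-2$.

For $j=0$, formula (2.4) exhibits the map as a finite extension of copies of $A/p\to R\Gamma(G,\mathcal O/p)$. This is injective on $H^0$, since $A$ is normal. So the cone contributes only to homotopy groups of degree at most $0$.

Thus $\pi_q$ of the cone of $\gamma/p$ is pro-zero for $q\ge\max(1,d-1)$. ∎

## 4. Hesselholt's conjecture

Let $K$ be as in 1.1, with uniformizer $\pi$. We take $\pi=p$ if $K$ is absolutely unramified. Now $A=\mathcal O_K$ and $d=1$, and $\mathcal O$ is the ring of integers of the completed algebraic closure $C$. We must pass to $\mathbb Q_p/\mathbb Z_p$-coefficients and compare $\gamma$ with the canonical map.

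**4.1. Recollections.** We use the following facts.

(i) The spectrum $\mathrm{THH}(\mathcal O_K,\langle\pi\rangle)$ is equivalent to $\mathrm{THH}(\mathcal O_K|K)$ as a cyclotomic $\mathrm{THH}(\mathcal O_K)$-module. This equivalence identifies the residue sequence
$$\mathrm{THH}(\mathcal O_K)\to\mathrm{THH}(\mathcal O_K,\langle\pi\rangle)\to\mathrm{THH}(k)[1]$$
with the localization sequence [Lun25].

(ii) We have $\mathrm{TR}^n_0(\mathcal O_K)=W_n(\mathcal O_K)$ and $\mathrm{TR}^n_*(k)=W_n(k)[\sigma_n]$. Here $|\sigma_n|=2$, and $R\sigma_{n+1}$ is a unit times $p\sigma_n$ [HM97].

(iii) For $q>0$, the module $\mathrm{THH}_q(\mathcal O_K)$ has finite length, and it vanishes for even $q$ [LM00]. By the homotopy orbit sequences and (ii), $\mathrm{TR}_q^n(\mathcal O_K)$ and $\mathrm{TR}^n_q(\mathcal O_K,\langle\pi\rangle)$ have finite length over $W_n(\mathcal O_K)$ for $q>0$.

(iv) There is a $p$-adic equivalence $\mathrm{TR}^n(\mathcal O_{\bar K}|\bar K)\simeq\mathrm{TR}^n(\mathcal O)$ [Hes06]. Indeed, the residue terms die in the colimit, because the transition maps are multiples of the ramification indices.

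**Lemma 4.2.** *Let $L=\mathrm{TR}^n_{2j}(\mathcal O)$ with $j\ge1$. Then $H^a(G,L/p)=0$ for $a\ge2$. The group $H^a_{\rm cont}(G,L)$ vanishes for $a\ne1$ and has finite exponent for $a=1$. Finally, $H^a(G,L\otimes\mathbb Q_p/\mathbb Z_p)=0$ for $a>0$.*

*Proof.* The discrete $G$-module $L/p$ is a $\bar k$-vector space with semilinear action. The inertia group has cohomological dimension at most $1$ by Lang's theorem. Semilinear representations of $\mathrm{Gal}(\bar k/k)$ have no higher cohomology. This proves the first assertion. By $p$-completeness, $H^a_{\rm cont}(G,L)=0$ for $a\ge2$.

The maps $F^iR^{n-1-i}$ identify $L[1/p]$ with $C(j)^n$, which has no continuous $H^0$ or $H^1$ [Tat67]. So $H^0_{\rm cont}(G,L)=0$, and $H^1_{\rm cont}(G,L)$ is torsion. A derived $p$-complete torsion group has finite exponent. The last assertion follows from the sequence $L\to L[1/p]\to L\otimes\mathbb Q_p/\mathbb Z_p$. ∎

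**Proposition 4.3.** *For $q>0$, the map $\gamma$ induces a pro-isomorphism*
$$\gamma_q\colon\{\mathrm{TR}^n_q(\mathcal O_K,\langle\pi\rangle;\mathbb Q_p/\mathbb Z_p)\}_n\to\{\mathrm{TR}^n_q(\mathcal O;\mathbb Q_p/\mathbb Z_p)^G\}_n .$$

*Proof.* Let $Y^n=\mathrm{TR}^n(\mathcal O)^{hG}$, and let $Q^n$ be the cone of $\gamma$. By Lemma 4.2, $\pi_qY^n$ has finite exponent for $q>0$ and vanishes for positive even $q$. The map $\gamma$ is injective on $\pi_0=W_n(\mathcal O_K)$. Together with (iii), this shows that $\pi_qQ^n$ has finite exponent for $q>0$.

Fix $n$ and $q>0$, and choose $s$ with $p^s\pi_qQ^n=0$. Then $\pi_qQ^n$ injects into $\pi_q(Q^n/p^s)$. The system $\{\pi_q(Q^{n'}/p^s)\}_{n'}$ is pro-zero, by the proof of Theorem C and induction on $s$. Hence $\pi_qQ^{n'}\to\pi_qQ^n$ is zero for large $n'$. So $\gamma$ is a pro-isomorphism on $\pi_q$ for $q>0$.

For $q\ge2$, the $q$th homotopy group with $\mathbb Q_p/\mathbb Z_p$-coefficients is $\pi_{q-1}$, both for the source of $\gamma$ and for $Y^n$. This proves the proposition for odd $q\ge3$, where both sides are pro-zero.

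For even $q$, the descent spectral sequences of the $Y^n/p^s$ have two columns by Lemma 4.2. Their edge maps give
$$\pi_q(Y^n;\mathbb Q_p/\mathbb Z_p)\cong\mathrm{TR}^n_q(\mathcal O;\mathbb Q_p/\mathbb Z_p)^G,$$
which proves this case. For $q=1$, both sides vanish. ∎

**4.4. The canonical map.** The equivalence in (i) is not asserted to be natural in $K$, so we must still compare $\gamma_q$ with the canonical map. Let $\delta$ denote Connes' operator, and let $[\pi]$ be the Teichmüller representative of $\pi$.

**Lemma 4.5.** *The class $\delta[\pi]$ does not lie in $[\pi]\cdot\mathrm{TR}^2_1(\mathcal O_K)$.*

*Proof.* If $e>1$, restrict to $\mathrm{TR}^1_1=\Omega^1_{\mathcal O_K/W(k)}$. This module is non-zero and generated by $d\pi$, so Nakayama's lemma applies.

If $e=1$, then $\pi=p$, and $\mathrm{THH}_1$ and $\mathrm{THH}_2$ vanish. Thus $\delta V$ identifies $\mathcal O_K/p$ with $\mathrm{TR}^2_1=H_1(C_p,\mathcal O_K)$. The element $[p]$ acts on this group through $F[p]=p^p$, hence by zero. On the other hand, $[p]=p+V(p^{p-1}-1)$ in $W_2$. So $\delta[p]=\delta V(p^{p-1}-1)\ne0$. ∎

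*Proof of Theorem A.* Use (i) and (iv) to regard the canonical map as a map $f_q$ with the same source and target as $\gamma_q$. Both maps are $W_n(\mathcal O_K)$-linear, and they agree on the image of $\mathrm{TR}^n_q(\mathcal O_K;\mathbb Q_p/\mathbb Z_p)$.

For $q\ge3$, the quotient by that image is pro-zero by (ii). Hence $f_q=\gamma_q$ as maps of pro-groups, and Proposition 4.3 applies. For $q=1$, both sides vanish.

For $q=2$, the source is the middle term of the exact sequence
$$0\to\mathrm{TR}_1^n(\mathcal O_K)\to\mathrm{TR}^n_1(\mathcal O_K,\langle\pi\rangle)\to W_n(k)\to0 .$$
The circle of weight zero gives $R$-compatible classes $\lambda=\operatorname{dlog}\pi$ with residue $1$. They satisfy $[\pi]\lambda=\delta[\pi]$. This holds in the universal case, because rotating the identity loop of $S^1$ is the same as translating it.

Let $\Gamma^n$ be the quotient of the target by the image of $\mathrm{TR}^n_1(\mathcal O_K)$. The two maps induce $\bar f,\bar\gamma\colon W_n(k)\to\Gamma^n$, and $\bar\gamma$ is a pro-isomorphism. Taking limits and using linearity, we find $c\in W(k)$ with $\bar f=c\bar\gamma$. It suffices to show that $c$ is a unit.

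Lift $c$ to $\tilde c\in W(\mathcal O_K)$. For each $n$, the element $f_2(\lambda)-\tilde c\,\gamma_2(\lambda)$ comes from $\mathrm{TR}_1^n(\mathcal O_K)$. Multiply it by $[\pi]$. Since $\mathrm{TR}^n_1(\mathcal O_K)$ maps to the target with pro-zero kernel, restricting from large $n$ gives
$$(1-\tilde c)\,\delta[\pi]\in[\pi]\cdot\mathrm{TR}^2_1(\mathcal O_K).$$
By Lemma 4.5, $1-\tilde c$ is not a unit of the local ring $W_2(\mathcal O_K)$. Therefore $c$ is a unit, which proves (1).

The levelwise vanishing in (2) is Lemma 4.2, since the groups for odd $q$ are zero. The only remaining contribution to higher continuous cohomology is $\lim^1$ of the invariants. By (1) and (iii), that system is pro-isomorphic to a system of modules of finite length. Its $\lim^1$ therefore vanishes. ∎

**Remark 4.6.** The logarithmic structure is necessary. The proof shows that, with $\mathrm{TR}^n(\mathcal O_K)$ in place of $\mathrm{TR}^n(\mathcal O_K|K)$, the map of Theorem A has cokernel $\{W_n(k)\}_n$ for $q=2$.
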